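\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{claim}{Claim}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sKk}{\mathfrak{s}_{K/k}}
\newcommand{\SKk}{\mathfrak{S}_{K/k}}
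\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ui}{{\underline{\iota}}}
\newcommand{\ul}{{\underline{l}}}
\newcommand{\um}{{\underline{m}}}
\newcommand{\unu}{{\underline{\nu}}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\bPf}{\noindent\textsc{Proof.}\ }
\newcommand{\Pfof}[1]{\noindent\textsc{Proof of #1.}\ }
\newcommand{\ePf}{\hspace*{\fill}~$\Box$\par\medskip}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}
\title{Twisted Zeta-Values at $s=0$ and Fitting Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

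\section{Introduction}
Let $k$ be a totally real field of degree $d$, let $K/k$ be a finite abelian extension with group $G$ and let $p$ be a prime number. In~\cite{So1}, Solomon multiplied the value at $s=0$ of an equivariant twisted zeta-function $\Phi_{K/k}$ by a $p$-adic regulator on the $p$-semilocal units $U_p(K)$. This gives a map
\[
\sKk:{\textstyle\bigwedge^d_{\Z G}}U_p(K)\longrightarrow\Q_pG
\]
whose image $\SKk$ is, by the functional equation, a counterpart at $s=1$ of the Stickelberger ideal. Both factors of $\sKk$ can have large denominators. Nevertheless, the main result of that paper (Theorem~4.1) asserts that
\begin{equation}\label{eq:old}
\SKk\subset p^{\delta}\Z_pG,\qquad \delta:=\sum_{\fp|p,\ \fp\text{ unramified in }K}[k_\fp:\Q_p],
\end{equation}
under three hypotheses: $p$ is odd, $p$ splits completely in $k$, and either $\mu_p\not\subset K$ or some finite prime not dividing $p$ ramifies in $K/k$. Conjecture~5.2 of~\cite{So1} removes the third. The \emph{Integrality Conjecture} of~\cite{So2}, stated for odd $p$ and CM fields $K$, also removes the second. It amounts to the minus part of~(\ref{eq:old}) with $\delta$ replaced by the integer $\delta'\leq\delta$ defined by
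\[
p^{\delta'}:=\prod_{\fp|p,\ \fp\text{ unramified in }K}N\fp .
\]

Solomon proved this conjecture when $p$ is unramified in $K/\Q$, when $p\nmid|G|$ and, under a mild condition, when $K/\Q$ is abelian. Jones~\cite{Jo} showed that a case of the Equivariant Tamagawa Number Conjecture (ETNC) would imply it, and would even place $\SKk$ in the Fitting ideal of a ray class group. The minus part of the ETNC at $s=0$ is now a theorem of Bullach, Burns, Daoud and Seo~\cite{BBDS} for odd $p$, and of Dasgupta, Kakde and Silliman~\cite{DKS} for all $p$. To carry it across the functional equation one needs a local statement, a form of the $\varepsilon$-constant conjecture of~\cite{Ka,BB,Br}. The published cases known to us restrict the ramification at $p$: they include tame extensions, abelian extensions of $\Q_p$ and certain weakly ramified extensions~\cite{BB,Br,BC}. Accordingly, the recent work of Atsuta~\cite{At}, which takes this route following Burns and Sano~\cite{BS}, concerns the cyclotomic tower over a field unramified at $p$.

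We shall determine the ideal generated by each value $\sKk(u_1\wedge\ldots\wedge u_d)$, with no hypothesis on $k$, $K$ or $p$. There is a natural $\Z_pG$-module $Y_K$ which receives a reciprocity map from $U_p(K)$. (For odd $p$ and CM fields $K$, its minus part is that of the Galois group of the maximal abelian pro-$p$ extension of $K$ unramified outside $p$ and the primes ramified in $K/k$.) Our main result, Theorem~\ref{thm:main}, is the formula
\[
\sKk(u_1\wedge\ldots\wedge u_d)\,\Z_pG=p^{\delta'}\Fitt_{\Z_pG}\bigl(Y_K/\langle u_1,\ldots,u_d\rangle\bigr).
\]
It implies Conjecture~5.2 of~\cite{So1}, the Integrality Conjecture and an unconditional containment of Jones' type. It includes the prime $2$, where a further divisibility appears. We shall also see that $\delta'$ is the right exponent: (\ref{eq:old}) can fail when $p$ ramifies in $k$.

The paper is arranged as follows. Section~\ref{sec:defs} recalls $\sKk$ and introduces $Y_K$. Section~\ref{sec:det} states the theorem of~\cite{DKS} in the form we need. In Section~\ref{sec:main} we state the main result and reduce it, through the abelian case of the $\varepsilon$-constant conjecture, to an explicit local integrality statement. The latter is proved in Section~\ref{sec:res} for an arbitrary $p$-adic field $F$, by a residue theorem in $[F:\Q_p]$ variables. For $F=\Q_p$ this is in essence Coleman's description of the image of the logarithm~\cite{Co}, on which~\cite{So1} also draws. The passage to several variables was suggested by Deligne's use of symmetric powers of a curve to study $\varepsilon$-factors of rank one, and by Fargues' local Abel--Jacobi map~\cite{Fa}, from which the idea of multiplying Lubin--Tate periods is taken. Section~\ref{sec:rem} contains examples.

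We use the following conventions. An embedding $\bar\Q\to\C_p$ is fixed and suppressed, where $\bar\Q\subset\C$. We write $\fo$ for the valuation ring of $\C_p$ and $\be(x)$ for $\exp(2\pi ix)$. Characters of finite order take values in $\fo^\times$, and $\kappa$ is the $p$-adic cyclotomic character. The involution of a group ring which inverts group elements is written $x\mapsto x^\ast$. Local reciprocity maps $x\mapsto\sigma_x$ take uniformisers to arithmetic Frobenius elements. We write $S$ for the set of finite primes of $k$ which divide $p$ or ramify in $K$. We often use the fact that an element of $\fo G$ is a unit if all its character values are units.

\section{The Map $\sKk$ and the Module $Y_K$}\label{sec:defs}
Choose embeddings $\tau_1,\ldots,\tau_d:K\to\C_p$ extending the $d$ embeddings of $k$. For $u$ in $U_p(K)=(\Z_p\otimes\cO_K)^\times$ put $\lambda_i(u)=\sum_{g\in G}\log_p(\tau_i(gu))g\inv$. By definition,
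\[
\sKk(u_1\wedge\ldots\wedge u_d)=\sqrt{d_k}\,\Phi_{K/k}(0)^\ast\det(\lambda_i(u_t))_{i,t},
\]
where $d_k$ is the discriminant of $k$. This lies in $\Q_pG$ by~\cite[Prop.~3.4]{So1}, and a different choice of the $\tau_i$ multiplies it by an element of $\pm G$. All we need to know about $\Phi_{K/k}$ is the formula~\cite[eq.~(12)]{So1}: for each character $\chi$ of $G$,
\begin{equation}\label{eq:Phi}
\chi(\Phi_{K/k}(0)^\ast)=\frac{g(\chi\inv)}{d_kN\ff(\chi)}\,L(0,\chi\inv)\prod_{\fq\text{ ramified in }K}(1-N\fq\inv\chi(\fq)).
\end{equation}
Here $\chi$ is regarded as a primitive ray class character, $\ff(\chi)$ is the finite part of its conductor, and $\chi(\fq)=0$ if $\fq|\ff(\chi)$. The Gauss sum is $g(\chi)=\sum_x\be(\Tr x)\chi\inv(x\ff(\chi)\fD_k)$, where $\fD_k$ is the different and $x$ runs over totally positive representatives of the generators of $\ff(\chi)\inv\fD_k\inv/\fD_k\inv$ (see~\cite[Rem.~2.3]{So1}).

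We rewrite~(\ref{eq:Phi}) in local terms. Let $F$ be a finite extension of $\Q_l$ with valuation $v$, maximal ideal $\fp_F=(\pi)$, different $\fD_F$ and residue field $\F_q$. Put $|x|=q^{-v(x)}$, and let $\psi$ be the composite of $\Tr_{F/\Q_l}$, the map $\Q_l\to\Q_l/\Z_l\subset\Q/\Z$ and $\be$. Let $\chi$ be a character of $F^\times$ of finite order and conductor $\fp_F^a$. Put $\chi(\fp_F)=\chi(\pi)$ if $a=0$ and $\chi(\fp_F)=0$ otherwise, and set
\[
g_F(\chi)=\sum_y\chi(y)\psi(y),\qquad
\varepsilon(\chi)=\frac{1-q\inv\chi(\fp_F)}{g_F(\chi)\sqrt{N\fD_F}} .
\]
Here $y$ runs over the generators of $\fp_F^{-a}\fD_F\inv$ modulo the units congruent to $1$ modulo $\fp_F^a$. Recall that $g_F(\chi)g_F(\chi\inv)=\chi(-1)q^a$.

\begin{lemma}\label{lem:Phi}
There exists $\upsilon\in(\fo G)^\times$ such that, for every character $\chi$ of $G$ with local components $\chi_\fq$,
\[
\chi(\sqrt{d_k}\,\Phi_{K/k}(0)^\ast)=p^{\delta'}\chi(\upsilon)L(0,\chi\inv)\prod_{\fq\in S}\varepsilon(\chi_\fq).
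\]
\end{lemma}
\bPf For totally positive $x\in k$ we have $\prod_\fq\chi_\fq(x)=1$ and $\be(\Tr x)=\prod_\fq\psi_\fq(x)$, with products over all finite primes. The Chinese Remainder Theorem therefore gives $g(\chi)=\prod_\fq g_{k_\fq}(\chi_\fq)$, whence
\[
g(\chi\inv)/N\ff(\chi)=\prod_\fq\chi_\fq(-1)/g_{k_\fq}(\chi_\fq).
\]
The numbers $\chi_\fq(-1)$, and the numbers $g_{k_\fq}(\chi_\fq)$ for $\fq\notin S$, are values of $\chi$ at fixed elements of $G$, almost all trivial. Also $d_k/\prod_{\fq\in S}N\fD_{k_\fq}$ is prime to $p$. Finally, if $\fp|p$ is unramified in $K$ then $1-N\fp\inv\sigma_\fp$ is $N\fp\inv$ times a unit of $\Z_pG$. Now compare with~(\ref{eq:Phi}).\ePf

Let $G_S$ be the Galois group of the maximal extension of $k$ unramified at finite primes outside $S$. Any finitely generated $\Z_pG$-module $V$ is a $G_S$-module. Put $C_\fq(V)=R\Gamma(k_\fq,V)$, and define $C(V)$ and $C_c(V)$ as mapping fibres, so that there are exact triangles
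\begin{equation}\label{eq:tri}
C(V)\to R\Gamma(G_S,V)\to\bigoplus_{w|\infty}R\Gamma(k_w,V),\qquad
C_c(V)\to C(V)\to\bigoplus_{\fq\in S}C_\fq(V).
\end{equation}
Thus $C_c$ is the usual cohomology with compact support. For every $p$, the complexes $C_c(\Z_pG)$ and $C_\fq(\Z_pG)$ are perfect and commute with change of coefficients~\cite[Prop.~1.6.5]{FK}. The same is therefore true of $C(\Z_pG)$.

Let $X_K$ be the Galois group of the maximal abelian pro-$p$ extension of $K$ which is unramified outside $S$ and split at infinity. Let $Z_K$ be the kernel of the sum map $\bigoplus_w\Z_p\to\Z_p$, where $w$ runs over the infinite places of $K$.

\begin{lemma}\label{lem:Y}
The complex $C(\Z_pG)$ is represented by a map $\partial:(\Z_pG)^{d+m}\to(\Z_pG)^m$ in degrees $1$ and $2$, for some $m$. The cokernel $Y_K$ of the transpose of $\partial$ represents the functor $V\mapsto H^1(C(V))$, and there is an exact sequence of $\Z_pG$-modules
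\begin{equation}\label{eq:XYZ}
0\to X_K\to Y_K\to Z_K\to0 .
\end{equation}
\end{lemma}
\bPf Let $V$ be finite. The map $H^i(G_S,V)\to\bigoplus_{w|\infty}H^i(k_w,V)$ is injective for $i=0$, surjective for $i=2$ and bijective for $i\geq3$~\cite[I.4.10, I.4.16]{Mi}. So $C(V)$ is acyclic outside degrees $1$ and $2$. Tate's formula~\cite[I.5.1]{Mi} gives $|H^1(C(V))|/|H^2(C(V))|=|V|^d$. Applying this to the simple modules gives the first assertion, and the second follows by change of coefficients. For~(\ref{eq:XYZ}), take $V=(\Z/p^n\Z)G$ in the first triangle of~(\ref{eq:tri}), apply Shapiro's lemma, dualise and pass to the limit.\ePf

In other words, $Y_K$ is the first $p$-adic homology group of $\Spec\cO_{K,S}$ relative to the infinite places. Class field theory gives a map $U_p(K)\to X_K\subset Y_K$. We write $\langle u_1,\ldots,u_d\rangle$ for the $\Z_pG$-submodule of $Y_K$ generated by the images of $u_1,\ldots,u_d$.

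\section{The Value at $s=0$ as a Determinant}\label{sec:det}
For a perfect complex $C$ let $\bd(C)$ be the \emph{inverse} of its graded determinant. Thus a projective module placed in degree $1$ gives its top exterior power. We write $C(\chi)$, $z_\chi$ \emph{etc.}\ for the result of extending scalars to $\C_p$ along a character $\chi$. No Galois action on these scalars is intended.

Let $F/\Q_l$ be as above. Put $h=[F:\Q_p]$ if $l=p$ and $h=0$ otherwise. Let $L/F$ be finite abelian with group $D$, put $C_F=R\Gamma(F,\Z_pD)$ and let $\chi$ be a character of $D$. There is an exact triangle
\[
C_F^{\ur}(\chi)\to C_F(\chi)\to C_F^s(\chi)
\]
whose first term is unramified cohomology. That term is zero if $\chi$ is ramified, and otherwise it is the complex $1-\chi(\pi)\inv:\C_p\to\C_p$ in degrees $0$ and $1$. The identity map between its two terms gives a basis $1_\chi$ of $\bd(C_F^{\ur}(\chi))$. We normalise its sign, uniformly in $\chi(\pi)$, so that for $\chi\neq1$ acyclicity takes $1_\chi$ to $(1-\chi\inv(\fp_F))\inv$.

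By local class field theory, the only cohomology of $C_F^s(\chi)$ is the $h$-dimensional space of continuous, $\chi$-equivariant homomorphisms $\cO_L^\times\to\C_p$, in degree $1$. If $\iota_1,\ldots,\iota_h:L\to\C_p$ extend the continuous embeddings of $F$, a basis is given by
\[
\lambda_{i,\chi}(u)=\sum_{g\in D}\chi(g)\inv\log_p(\iota_i(gu)).
\]
Put $\lambda_\chi=\lambda_{1,\chi}\wedge\ldots\wedge\lambda_{h,\chi}$, which is $1$ if $h=0$. For $z\in\fo\otimes\bd(C_F)$ define $z(\chi)\in\C_p$ by
\[
z_\chi=z(\chi)\,1_\chi\otimes\lambda_\chi .
\]
These definitions are compatible with inflation of characters. If $\chi\neq1$ then $C_F(\chi)\simeq C_F^s(\chi)$, and under this identification
\begin{equation}\label{eq:generic}
(1-\chi\inv(\fp_F))\,z_\chi=z(\chi)\lambda_\chi .
\end{equation}

We return to $K/k$. The order of vanishing of $L(s,\chi)$ at $s=0$ is the multiplicity of $\chi$ in $\C_p\otimes Z_K$, or equally in $\C_p\otimes\cO_K^\times$. So $L(0,\chi)\neq0$ exactly when $\chi$ is totally odd, or $k=\Q$ and $\chi=1$. For such $\chi$, class field theory and~(\ref{eq:XYZ}) identify $H^1(C(\chi))$ with the space of continuous $\chi$-equivariant homomorphisms $U_p(K)\to\C_p$. This has dimension $d$, so $H^2(C(\chi))=0$. Hence the mapping fibre $C_f(\chi)$ of
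\begin{equation}\label{eq:qis}
C(\chi)\longrightarrow\bigoplus_{\fq\in S}C_\fq^s(\chi)
\end{equation}
is acyclic. The triangle $C_c(\chi)\to C_f(\chi)\to\bigoplus_\fq C_\fq^{\ur}(\chi)$ then gives an isomorphism
\begin{equation}\label{eq:triv}
\bd(C_c(\chi))\otimes\bigotimes_{\fq\in S}\bd(C_\fq^{\ur}(\chi))\cong\C_p .
\end{equation}

\begin{thm}[Dasgupta--Kakde--Silliman; Burns--Greither and Flach for $k=\Q$]\label{thm:DKS}
There is a $\Z_pG$-basis $z_c$ of $\bd(C_c(\Z_pG))$ such that~(\ref{eq:triv}) takes $z_{c,\chi}\otimes\bigotimes_\fq1_{\chi_\fq}$ to $L(0,\chi\inv)$ whenever $L(0,\chi)\neq0$.
\end{thm}
At these characters there is no regulator or period, and this is the assertion of the ETNC of~\cite{BF} for $h^0(\Spec K)$. For $k=\Q$ it is proved in~\cite{BG,Fl}. For $k\neq\Q$ the characters concerned are the odd characters of the maximal CM subfield $K'$ of $K$, if there is one. The ETNC over $\Z[\Gal(K'/k)]/(1+c)$, where $c$ is complex conjugation, is~\cite[Thm.~1]{DKS}; see \S1.1 there for the equivalence of the various formulations. A basis over the $p$-adic completion of this ring lifts to a basis over $\Z_pG$, because $\Z_pG$ is semilocal. For odd $p$ one may use~\cite{BBDS} instead.

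\section{The Ideal $\SKk$}\label{sec:main}
\begin{thm}\label{thm:main}
Let $k$ be any totally real field, $K/k$ any finite abelian extension and $p$ any prime. Then for all $u_1,\ldots,u_d\in U_p(K)$,
\[
\sKk(u_1\wedge\ldots\wedge u_d)\,\Z_pG=p^{\delta'}\Fitt_{\Z_pG}\bigl(Y_K/\langle u_1,\ldots,u_d\rangle\bigr).
\]
In particular, $\SKk$ is the sum of the right-hand sides over all $u_1,\ldots,u_d$.
\end{thm}
\begin{cor}\label{cor:IC}
We always have $\SKk\subset p^{\delta'}\Z_pG$. Thus the Integrality Conjecture holds, and~(\ref{eq:old}) holds for every $K$ if $p$ is unramified in $k$.
\end{cor}
Let $\Cl_K'$ be the $p$-part of the ray class group of $K$ modulo the product of its finite primes which are ramified over $k$ and do not divide $p$.
\begin{cor}\label{cor:Cl}
The ideal $p^{-\delta'}\SKk$ annihilates $\Cl_K'$. Suppose moreover that $K$ is a CM field.
\begin{enumerate}
\item If $p$ is odd then $\SKk^-\subset p^{\delta'}\Fitt_{(\Z_pG)^-}((\Cl_K')^-)$. Equality holds if the minus part of the pro-$p$ part of $U_p(K)$ can be generated by $d$ elements over $\Z_pG$.
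\item If $p=2$ and $d\geq2$ then $\SKk\subset2^{\delta'+d-2}(1-c)\Z_2G$.
\end{enumerate}
\end{cor}
\Pfof{the Corollaries} The inclusion in Corollary~\ref{cor:IC} is immediate, and $\delta'=\delta$ if $p$ is unramified in $k$. The map considered in~\cite{So2} is the minus part of $\prod_\fq(1-N\fq\inv\sigma_\fq)\sKk$, where $\fq$ runs over a finite set of unramified primes including all those dividing $p$. It is therefore integral.

The module $Y_K/\langle u_1,\ldots,u_d\rangle$ maps onto the cokernel of $U_p(K)\to Y_K$, which is an extension of $Z_K$ by $\Cl_K'$. This proves the annihilation statement. It also proves~1, since $Z_K^-=0$ for odd $p$. For~2, note that $Z_K$ maps onto $(\Z_2G/(1-c))^{d-1}$ and that $(1-c)^{d-1}=2^{d-2}(1-c)$.\ePf

We deduce the Theorem from the following local statement, in the notation of Section~\ref{sec:det}. It is the form of the $\varepsilon$-constant conjecture mentioned in the Introduction. Its truth does not depend on the choice of the $\iota_i$.
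\begin{claim}\label{claim}
For every finite abelian extension $L/F$ of $l$-adic fields, there is an $\fo D$-basis $z$ of $\fo\otimes\bd(C_F)$ such that $z(\chi)=\varepsilon(\chi)$ for all characters $\chi$ of $D$.
\end{claim}

\Pfof{Theorem~\ref{thm:main}} Fix a prime of $K$ above each $\fq\in S$, and choose the $\tau_i$ so that they induce the chosen primes above $p$. Extending scalars from the decomposition group to $G$, the Claim gives a basis $z_\fq$ of $\fo\otimes\bd(C_\fq(\Z_pG))$ for each $\fq\in S$. The functionals $\lambda_{i,\chi}$ at the primes above $p$, taken together, are the $\chi\circ\lambda_i$. By~(\ref{eq:tri}), $z=z_c\otimes\bigotimes_\fq z_\fq$ is an $\fo G$-basis of $\fo\otimes\bd(C(\Z_pG))$.

Suppose $L(0,\chi)\neq0$. The maps $C_c(\chi)\to C_f(\chi)\to C(\chi)$ filter $C(\chi)$ with graded pieces $C_c(\chi)$, $\bigoplus C_\fq^{\ur}(\chi)$ and $\bigoplus C_\fq^s(\chi)$. Theorem~\ref{thm:DKS} therefore gives
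\begin{equation}\label{eq:zchi}
z_\chi=\pm L(0,\chi\inv)\prod_{\fq\in S}\varepsilon(\chi_\fq)\cdot(\chi\circ\lambda_1)\wedge\ldots\wedge(\chi\circ\lambda_d)
\end{equation}
in $\bigwedge^dH^1(C(\chi))$. Since each $C_\fq^{\ur}(\chi)$ has Euler characteristic zero, the sign depends only on the ordering of the $\tau_i$.

Lift the images of $u_1,\ldots,u_d$ in $Y_K$ to linear forms on $(\Z_pG)^{d+m}$. Together with $\partial$ they define an endomorphism of $(\Z_pG)^{d+m}$ whose transpose presents $Y_K/\langle u_1,\ldots,u_d\rangle$. Its determinant $a$ generates the Fitting ideal. Let $z'$ be the basis of $\bd(C(\Z_pG))$ given by the standard bases. If $L(0,\chi)\neq0$ then $\partial$ is surjective at $\chi$, and $\chi(a)$ is the value of $z'_\chi$ on $u_1\wedge\ldots\wedge u_d$, up to a sign depending only on $d$ and $m$. As $z'\in(\fo G)^\times z$, Lemma~\ref{lem:Phi} and~(\ref{eq:zchi}) provide $\upsilon'\in(\fo G)^\times$ such that
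\[
\chi(\sKk(u_1\wedge\ldots\wedge u_d))=\chi(p^{\delta'}\upsilon'a)
\]
for all such $\chi$. For the other characters the left side vanishes by~(\ref{eq:Phi}). So does the right side, because $Y_K/\langle u_1,\ldots,u_d\rangle$ maps onto $Z_K$. Thus $\sKk(u_1\wedge\ldots\wedge u_d)$ and $p^{\delta'}a$ generate the same $\fo G$-module. Both lie in $\Q_pG$ and $\fo$ is faithfully flat over $\Z_p$, so they generate the same $\Z_pG$-module.\ePf

The substance of the Claim lies in the next result, whose proof is postponed to Section~\ref{sec:res}. For a locally constant function $\phi$ on $\cO_F$, put $\hat\phi(y)=\int_{\cO_F}\phi(x)\psi(xy)\,dx$, where $\cO_F$ has volume $1$. If $\int\phi=0$ then $\hat\phi$ has compact support in $F^\times$.

\begin{prop}\label{prop:key}
Suppose $l=p$. Let $n,r\geq1$, let $U=1+p^n\cO_F$ and let $L/F$ be the abelian extension with norm group $U\pi^{r\Z}$. Let $c_1,\ldots,c_h:(F^{\rm ab})^\times\to\Z_p$ be homomorphisms, and define $b_t\in L$ by
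\[
c_t(u)=\Tr_{L/\Q_p}(b_t\log_pu)\qquad\text{for all }u\in\cO_L^\times .
\]
Let $\phi:\cO_F\to\Z$ be locally constant, invariant under multiplication by $U$ and of integral zero. Then
\begin{equation}\label{eq:key}
\frac{1}{\sqrt{N\fD_F}}\Bigl(\sum_{y\in F^\times/U}|y|\hat\phi(y)\sigma_y\Bigr)\det\Bigl(\sum_{g\in D}\iota_i(gb_t)g\Bigr)_{i,t}\in\fo D .
\end{equation}
\end{prop}

\Pfof{Claim~\ref{claim}} We proceed in five steps.

\step{Step 1: $l\neq p$.} Let $I'$ be the prime-to-$p$ part of the inertia subgroup of $D$. We treat separately the factors $R$ of $\fo D$ given by the characters of $I'$. If the character is non-trivial, the complex over $R$ is acyclic and all $\chi$ belonging to $R$ have the same non-trivial conductor. So $\chi\mapsto g_F(\chi)$ is given by an element of $R$. It is a unit because $p\nmid q$, and the assertion follows.

If the character is trivial, inertia acts on $R$ through its pro-$p$ quotient, with generator $s$ say, and $s^q=s$ in $R$. Put $\sigma=\sigma_\pi$ and $N_q=1+s+\ldots+s^{q-1}$. Taking cohomology first of inertia and then of Frobenius represents $R\otimes C_F$ by
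\[
R\xrightarrow{(s-1,\ 1-\sigma\inv)}R^2\xrightarrow{(1-\sigma\inv N_q,\ 1-s)}R .
\]
For an acyclic complex of this shape with maps $(x,y)$ and $t\cdot(y,-x)$, the standard basis of $\bd$, suitably signed, corresponds to $t$. Call this basis $z_0$. If $\chi$ is ramified then $\chi(N_q)=1$ and $z_0(\chi)=1$. If $\chi$ is unramified then $\chi(N_q)=q$, the complex is the direct sum of $C_F^{\ur}(\chi)$ and $C_F^s(\chi)$, and $z_0(\chi)=1-q\chi(\pi)\inv$. Let $g_0=\sum\psi(y)\sigma_y\in R$, summed over the generators of $\fp_F\inv\fD_F\inv$ modulo $1+\fp_F$. In the two cases $\chi(g_0)$ is $g_F(\chi)$ and $-\chi(\pi)\inv g_F(\chi)$ respectively. Hence $N_q$ and $g_0$ are units, and $z=(N_qg_0\sqrt{N\fD_F})\inv z_0$ is as required.

\step{Step 2: $l=p$ and $L/F$ unramified.} Now $C_F^{\ur}$, $C_F^s$ and the basis $1_\chi$ are all defined over $\Z_pD$. By local class field theory and the vanishing of $H^2(L,\Q_p/\Z_p)$, the dual of $C_F^s[1]$ is the module $U^1(L)$ of principal units. Let $a_1,\ldots,a_h$ be a $\Z_p$-basis of $\cO_F$ and let $x$ generate a normal integral basis of $L/F$. The units $u_t=\exp(p^2a_tx)$ form a $\Z_pD$-basis of $1+p^2\cO_L$. The quotient $U^1(L)/(1+p^2\cO_L)$ is filtered by $2v(p)-1$ copies of $\F_qD$. So a basis of $\bd(C_F^s)$ takes on $u_1\wedge\ldots\wedge u_h$ the value $p^{2h}/q$ times a unit.

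The resolvents $\sum_g\iota_i(gx)g\inv$ are units of $\fo D$. So $\chi\mapsto\lambda_\chi(u_1\wedge\ldots\wedge u_h)$ is given by $p^{2h}\sqrt{N\fD_F}$ times a unit. Also $\chi\mapsto q\sqrt{N\fD_F}\,\varepsilon(\chi)$ is given by the unit $(q-\sigma_\pi)\sigma_\pi^{v(\fD_F)}$. The Claim follows in this case.

\step{Step 3: $l=p$, non-trivial characters.} Let $L_n/F$ have norm group $(1+p^n\cO_F)\pi^{rp^n\Z}$ and Galois group $D_n$, where $r$ is chosen so that $L_\infty=\bigcup L_n$ contains $L(\mu_{p^\infty})$. Then $\cG=\Gal(L_\infty/F)$ is the product of a finite group and $\Z_p^{h+1}$. Put $\Lambda=\varprojlim\Z_pD_n$ and $\Lambda_\fo=\varprojlim\fo D_n$, and regard their elements as functions on the characters of $\cG$ of finite order. Extend the $\iota_i$ to $L_\infty$. The complex $R\Gamma(F,\Lambda)$ is perfect. Choose a basis $z$ of $\bd(R\Gamma(F,\Lambda))$ and put
\[
\omega(\chi)=z(\chi)/\varepsilon(\chi).
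\]
It suffices to show that $\omega\in\Lambda_\fo^\times$.

We have $H:=H^1(F,\Lambda)=\Hom(L_\infty^\times,\Z_p)$, a homomorphism $c$ giving the map $u\mapsto\sum_gc(gu)g\inv$ from $L_n^\times$ to $\Z_pD_n$. Each $c$ extends to $(F^{\rm ab})^\times$, since $F^{\rm ab}/L_\infty$ has degree prime to $p$. If $b\in L_n$ corresponds to $c$ as in Proposition~\ref{prop:key} and $\chi$ is a character of $D_n$, then on units
\[
c_\chi=\sum_{i=1}^h\Bigl(\sum_{g\in D_n}\iota_i(gb)\chi(g)\Bigr)\lambda_{i,\chi}.
\]
For $\theta\in\bigwedge^h_\Lambda H$, write $\theta[\chi]\lambda_\chi$ for the restriction of $\theta_\chi$ to units. If $\theta=c_1\wedge\ldots\wedge c_h$, then $\theta[\chi]$ is the value of $\chi$ on the determinant in~(\ref{eq:key}).

Take $\phi=\mathbf 1_U-p^h\mathbf 1_{pU}$ with $U=1+p^n\cO_F$. Then $\hat\phi(y)=\hat{\mathbf 1}_U(y)-\hat{\mathbf 1}_U(py)$, where $\hat{\mathbf 1}_U$ equals $p^{-nh}\psi$ on $p^{-n}\fD_F\inv$ and vanishes elsewhere. Consider the sum of $\hat{\mathbf 1}_U(y)\chi(y)$ over the classes $y\in F^\times/U$ of valuation $i-v(\fD_F)$. If $\chi$ has conductor $\fp_F^a$ with $a>0$, it is $q^{-a}g_F(\chi)$ for $i=-a$ and zero otherwise. If $\chi$ is unramified, it is $\chi(\pi)^ig_F(\chi)$ times $1-q\inv$, $-q\inv$ or $0$ according as $i\geq0$, $i=-1$ or $i<-1$. Summing over $i$ (the geometric series may be summed in $\C$) gives in both cases
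\[
\frac1{\sqrt{N\fD_F}}\sum_{y\in F^\times/U}|y|\hat\phi(y)\chi(y)=(1-p^h\chi(p)\inv)\,\frac{1-\chi\inv(\fp_F)}{\varepsilon(\chi)} .
\]
Since $1-p^h\sigma_p\inv\in\Lambda^\times$, Proposition~\ref{prop:key} for all the $L_n$ shows that
\begin{equation}\label{eq:meas}
\chi\longmapsto(1-\chi\inv(\fp_F))\,\theta[\chi]/\varepsilon(\chi)\quad\text{lies in $\Lambda_\fo$ for every }\theta\in{\textstyle\bigwedge^h_\Lambda}H .
\end{equation}

Let $\fa$ be the product of the kernels of the maps $\Lambda\to\Z_p$ given by $1$ and by $\kappa$. If a prime $\mathfrak P$ of $\Lambda$ does not contain $\fa$, then $H^0(F,\Lambda/\mathfrak P)=0$ and, by local duality, $H^2(F,\Lambda)_{\mathfrak P}=0$. So after inverting any $s\in\fa$, the complex $R\Gamma(F,\Lambda)$ becomes a projective module of rank $h$ in degree $1$. Hence $s^Nz$ is the image of some $\theta\in\bigwedge^h_\Lambda H$ for large $N$. By~(\ref{eq:generic}) and~(\ref{eq:meas}), $s^N\omega$ agrees with an element of $\Lambda_\fo$ wherever $\chi(s)\neq0$. Thus $s^{N+1}\omega\in\Lambda_\fo$.

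Since $h+1\geq2$, we may choose $\gamma_1,\gamma_2$ in a basis of $\Z_p^{h+1}\subset\cG$. The elements $s_i=(\gamma_i-1)(\gamma_i-\kappa(\gamma_i))$ of $\fa$ are distinguished polynomials in different variables, so $s_1^N,s_2^N$ is a regular sequence in $\Lambda_\fo$. The identity $s_2^N(s_1^N\omega)=s_1^N(s_2^N\omega)$ for large $N$ therefore gives $\omega'\in\Lambda_\fo$ with $s_1^N\omega'=s_1^N\omega$. For any $s\in\fa$ and large $N'$, the element $s^{N'}(\omega-\omega')$ of $\Lambda_\fo$ is killed by $s_1^N$, so it vanishes. Every $\chi\neq1$ is non-zero on some $s\in\fa$. Thus $\omega(\chi)=\omega'(\chi)$ for all $\chi\neq1$.

\step{Step 4: the trivial character.} By Step~2, the restriction of $\omega-\omega'$ to unramified characters lies in $\varprojlim\fo[\Z/rp^n\Z]$. By Step~3 it is killed by $\sigma_\pi-1$, which is not a zero-divisor in that ring. So $\omega=\omega'$ lies in $\Lambda_\fo$.

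\step{Step 5: $\omega$ is a unit.} Every character is congruent to one of order prime to $p$. So it is enough to show that $\prod_\chi\omega(\chi)\in\fo^\times$, where $\chi$ runs over the characters of the maximal subextension $F'/F$ of $L_\infty/F$ of degree prime to $p$. By Shapiro's lemma, the direct sum over these $\chi$ of the complexes $C_F^s(\chi)$, with their natural $\fo$-structures, is the complex $C_{F'}^s(1)$ with its $\fo$-structure. The wedge product of the $\lambda_\chi$ is a unit times the element $\lambda_1$ for $F'$, since $p\nmid[F':F]$. By the conductor--discriminant formula, $\prod_\chi\varepsilon(\chi)$ is a unit times the number $\varepsilon(1)$ for $F'$. So the assertion is Step~2 for the trivial extension $F'/F'$.\ePf

\section{A Residue Formula for Lubin--Tate Periods}\label{sec:res}
This section proves Proposition~\ref{prop:key}, whose notation we keep. We write $q=p^f$, and $\Tr$, $N$ for the trace and norm of $F/\Q_p$. The plan is to exhibit each coefficient of~(\ref{eq:key}) as a sum of residues over a fundamental domain for a group $\Gamma\cong\Z^{h-1}$ of partial Frobenius maps.

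Let $E\subset\C_p$ be the completion of $F^{\rm ab}$. It is a perfectoid field containing $W:=W(\bar\F_p)$. Put $A=W(\cO_{E^\flat})\subset\Ainf=W(\cO_{\C_p^\flat})$, with Frobenius $\varphi$ and Fontaine's map $\vartheta:\Ainf\to\fo$. Let $\epsilon=(\be(1/p^i))_{i\geq0}\in E^\flat$, $\mu=[\epsilon]-1$ and $\xi=\mu/\varphi\inv(\mu)$. Then $\xi$ generates the kernel of $\vartheta$ on both rings, and $\psi(y)=\vartheta([\epsilon^{\Tr y}])$. For $x\in F^\times$, the automorphism $\alpha_x=\sigma_x\varphi^{-fv(x)}$ of $A$ is $W$-linear.

Let $\Omega$ be the set of continuous embeddings $\iota:E\to\C_p$ which act on $W$ by an integral power $\varphi^{\nu(\iota)}$ of Frobenius. The elements of $\Omega$ with a given restriction to $F$ form an $F^\times$-torsor under $\iota\mapsto\iota\sigma_x$. Each $\iota$ gives a $W$-linear map $\tilde\iota=W(\iota^\flat)\varphi^{-\nu(\iota)}:A\to\Ainf$, and $\widetilde{\iota\sigma_x}=\tilde\iota\alpha_x$. The map $\vartheta\tilde\iota$ has kernel $(\varphi^{\nu(\iota)}\xi)$ and determines $\iota$. Define $\kappa(\iota)\in\Z_p^\times$ by $\iota^\flat(\epsilon)=\epsilon^{\kappa(\iota)}$.

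\subsection{Residue Functionals}
Put $M=W(E^\flat)/A$. For $x\in E$, let $\{x\}\in M[1/p]$ be the class of any $x'\in\xi\inv A[1/p]$ with $\vartheta(\mu x')=x$. The following lemma rests on the comparison of Kummer and Artin--Schreier--Witt theory due to Fontaine and Abrashkin (\emph{cf.}~\cite{Ab}).

\begin{lemma}\label{lem:beta}
For each $t$ there is a $W$-linear map $\beta_t:M\to W$ such that $\beta_t\alpha_\pi^r=\kappa(\sigma_\pi)^{-r}\beta_t$ and
\[
\beta_t(\varphi^\nu\{x\})=\sum_{\iota\in\Omega/U,\ \nu(\iota)=\nu}\iota(b_tx)\qquad\text{for all $x\in LW$ and $\nu\in\Z$.}
\]
\end{lemma}
\bPf Artin--Schreier--Witt theory, Kummer theory and the choice of $\epsilon$ give
\[
W(E^\flat)/(1-\varphi\inv)\cong H^1(E,\Z_p)\cong\varprojlim_i\,(F^{\rm ab})^\times/p^i .
\]
Since $E$ has algebraically closed residue field, $(1-\varphi\inv)A=A$. Composing with $c_t$ therefore gives a $\varphi$-invariant map $\tilde c:M\to\Z_p$. We claim that
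\begin{equation}\label{eq:rec}
\tilde c(\{\log_pu\})=c_t(u)\qquad(u\in\cO_L^\times).
\end{equation}
Replacing $u$ by a power, we can choose $u^\flat=(u,u^{1/p},\ldots)$ so close to $1$ that $[u^\flat]\in1+(p^2,\mu^2)\Ainf$. Let $x\in\Ainf$ lift $\log[u^\flat]\in\Ainf/\mu^2$. Define the Kummer character $k_u$ on the absolute Galois group of $E$ by $gu^\flat=u^\flat\epsilon^{k_u(g)}$. Then
\[
gx\equiv x+k_u(g)\mu\pmod{\mu^2},\qquad x\equiv p\varphi\inv(x)\equiv\xi\varphi\inv(x)\pmod{\varphi\inv(\mu)}.
\]
So $(1-\varphi\inv)(x/\mu)=(x-\xi\varphi\inv x)/\mu$ lies in $\xi\inv\Ainf$. As $\vartheta(x)=\log_pu$, it is congruent modulo $\Ainf$ to a representative $x'\in\xi\inv A$ of $\{\log_pu\}$. We can thus solve $(1-\varphi\inv)x''=x'$ with $x''\in x/\mu+\Ainf$. Now $(g-1)x''$ lies in $\Z_p$. It has the same image as $k_u(g)$ under $\Ainf\to W$, because $g$ acts trivially on the residue field. Hence the two are equal, which proves~(\ref{eq:rec}).

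Let $\sigma=\sigma_\pi^r$ act on $M$ by $\sigma\star m=\kappa(\sigma)\sigma(m)$, so that $x\mapsto\{x\}$ is equivariant. Write $M_0$ and $W_0$ for the invariants of $\sigma$ in $M$ and $W$. The action is semilinear and has finite orbits on each $M/p^i$. So $M=W\hat\otimes_{W_0}M_0$ by Galois descent. Let $\beta_t$ be the $W$-linear extension of the unique $W_0$-linear map $M_0\to W_0$ whose trace to $\Z_p$ is $\tilde c$. It commutes with $\varphi$ and with $\sigma\star$, which gives the formula for $\beta_t\alpha_\pi^r$. Since $W_0[1/p]$ is the maximal unramified subfield of $L$, (\ref{eq:rec}) gives $\beta_t(\{x\})=\Tr_{L/W_0[1/p]}(b_tx)$ for $x\in L$. The case $\nu=0$ follows by $W$-linearity, and the general case on applying $\varphi^\nu$.\ePf

\subsection{Products of Periods}
Take the Lubin--Tate group for $\pi$ with logarithm $\sum_{i\geq0}\pi^{-i}Z^{q^i}$. A generator of its Tate module defines an element of $\cO_{E^\flat}$, whose Teichm\"uller lift we call $T$. By the theory of the field of norms, $A$ is the $(p,T)$-adic completion of $W[T^{1/p^\infty}]$, and $\alpha_\pi T=T^{1/q}$. Consider the period
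\[
t_\pi=\sum_{i\in\Z}\pi^{-i}T^{q^i},
\]
a function on the locus $pT\neq0$ in $\Spa(\cO_F\otimes_{W(\F_q)}A)$. It depends $F$-linearly on the chosen element of the Tate module, and its zeros are exactly the translates of $\vartheta$ by powers of $\varphi^f$~\cite[Props.~II.2.2, II.2.3]{FS}. By Lubin--Tate theory, $\alpha_xt_\pi=x\inv t_\pi$.

Let $e_0$ be the idempotent of $\cO_F\otimes_{\Z_p}W$ which cuts out $\cO_F\otimes_{W(\F_q)}W$, and let $\varphi$ act trivially on $\cO_F$. Put $\ell(T)=\sum_{i=0}^{f-1}\varphi^i(e_0t_\pi)$, a series with coefficients in $F\otimes_{\Z_p}W$. Then
\begin{equation}\label{eq:ell}
\alpha_x\ell=x\inv\ell,\qquad\varphi\ell=\varpi\ell\quad\text{with}\quad\varpi=\pi e_0+(1-e_0).
\end{equation}
Write $\ell_\tau$ for the component of $\ell$ at an embedding $\tau:F\to\C_p$. The description of the zeros of $t_\pi$ becomes:
\begin{itemize}
\item[(Z)] Let $x$ be a continuous $W$-homomorphism from $A$ to the valuation ring of a complete extension of $\C_p$, with $x(T)\neq0$. Then $\ell_\tau$ vanishes at $x$ if and only if $x=\vartheta\tilde\iota$ with $\iota\in\Omega$ and $\iota|_F=\tau$.
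\end{itemize}
In particular, at most one $\ell_\tau$ vanishes at a given $x$.

Let $\cA$ be the completed tensor product over $W$ of $h$ copies of $A$. It is the completion of $W[T_1^{1/p^\infty},\ldots,T_h^{1/p^\infty}]$ at $\fn=(p,T_1,\ldots,T_h)$, and it is the Witt ring of the perfect ring $\cA/p$. The group
\[
\Gamma=\{(\alpha_\pi^{rn_1},\ldots,\alpha_\pi^{rn_h}):n_i\in\Z,\ n_1+\ldots+n_h=0\}
\]
acts on it. The valuations of the $f$ components of $p/\varpi^h$ add up to zero, so there is $w\in(F\otimes W)^\times$ with $\varphi(w)\varpi^h=pw$. Put
\[
\cL=w\,\ell(T_1)\cdots\ell(T_h).
\]
This series is symmetric, fixed by $\Gamma$, and satisfies $\varphi\cL=p\cL$. Fix a $\Z_p$-basis $a_1,\ldots,a_h$ of $\cO_F$.

\begin{lemma}\label{lem:Psi}
There is a homomorphism $a\mapsto\Psi_a$ from $F$ to $\cA^\times$ with the following properties.
\begin{enumerate}
\item Each $\Psi_a$ is a Teichm\"uller element, has constant term $1$ and is fixed by $\Gamma$.
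\item If $\cA\to R$ is a continuous map to a torsion-free, complete ring with the $p$-adic topology, then $\log\Psi_a=\Tr(a\cL)$ in $R[1/p]$.
\item If $x$ is a continuous map from $\cA$ to the valuation ring of a complete, algebraically closed valued field $C$ of characteristic $p$, and $x(T_1\cdots T_h)\neq0$, then $x(\Psi_{a_s})\neq1$ for some $s$.
\end{enumerate}
\end{lemma}
\bPf For $\ul\in\Z^h$ put $|\ul|=\sum l_i$ and $T_\ul=\prod T_i^{p^{l_i}}$. Then $\Tr(a\cL)=\sum_\ul w_\ul(a)T_\ul$, where $w_\ul(a)\in W[1/p]$ is additive in $a$ and
\[
v_p(w_\ul(a))\geq-|\ul|/h-O_a(1),\qquad w_{\ul+(1,\ldots,1)}(a)=\varphi(w_\ul(a))/p .
\]
By Dwork's lemma, ${\rm AH}(b,Z)=\exp(\sum_{i\geq0}\varphi^i(b)Z^{p^i}/p^i)$ lies in $1+ZW[[Z]]$ for all $b\in W$. For large $j$ we may therefore form the convergent product
\[
\Psi_{a,j}=\prod_{-jh\leq|\ul|<h-jh}{\rm AH}(w_\ul(a),T_\ul)\in\cA .
\]
It is fixed by $\Gamma$, its logarithm is $\sum_{|\ul|\geq-jh}w_\ul(a)T_\ul$, and $\Psi_{a,j+1}=\varphi\inv(\Psi_{a,j})^p$. Hence $\Psi_{a,j}$ converges $p$-adically to a Teichm\"uller element $\Psi_a$. This gives~1. It also gives~2, because the terms $w_\ul(a)T_\ul$ tend to zero in $R[1/p]$.

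Suppose that 3 fails. Then the induced map $\cA\to W(\cO_C)$ takes each $\Psi_{a_s}$ to $1$. By~2, $\cL$ vanishes in every untilt of $C$ of characteristic zero. As the untilt varies, the $p$-adic valuations of the $T_i$ are all scaled by a factor ranging over a dense set of positive reals. So we can arrange that none of them lies in $p^{\Z}v_p(\vartheta T)$. By~(Z), $\cL$ is then invertible, a contradiction.\ePf

A tuple $\ui=(\iota_1,\ldots,\iota_h)\in\Omega^h$ defines a $W$-linear map $\tilde\ui:\cA\to\Ainf$ commuting with $\varphi$. We refer to $\vartheta\tilde\ui$ as `the point $\ui$'. Let $\Omega^\circ\subset\Omega^h$ be the set of tuples whose restrictions to $F$ are distinct. By~(Z), these are exactly the points of characteristic zero with $T_1\cdots T_h\neq0$ at which all components of $\cL$ vanish.

\begin{lemma}\label{lem:y}
There is a symmetric function $y:\Omega^\circ\to F^\times$ such that
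\[
\tilde\ui(\Psi_a)=[\epsilon^{\Tr(ay(\ui))}],\qquad\tilde\ui(\cL)=y(\ui)\otimes\mu\quad\text{in }F\otimes\Ainf/\xi^2 .
\]
It satisfies $y(\iota_1\sigma_{x_1},\ldots,\iota_h\sigma_{x_h})=y(\ui)/(x_1\cdots x_h)$. The number $N(y(\ui))\,|y(\ui)|/\prod_i\kappa(\iota_i)$ lies in $\Z_p^\times$ and is independent of $\ui$.
\end{lemma}
\bPf The element $\tilde\ui(\Psi_a)$ is the Teichm\"uller lift of a principal unit, and its image under $\vartheta$ has logarithm zero. So it is $[\epsilon^{b(a)}]$ with $b(a)\in\Q_p$. By Lemma~\ref{lem:Psi}, $b(a)\mu=\Tr(a\,\tilde\ui(\cL))$ modulo $\xi^2$. Thus $b$ is $\Q_p$-linear, which gives $y(\ui)\in F$ and both formulae. Part~3 of that lemma shows $y(\ui)\neq0$. The rest follows from~(\ref{eq:ell}) and the formula $\kappa(\sigma_x)=(N(x)|x|)\inv$.\ePf

\subsection{The Sum of the Residues}
Put $T_0=p$ and let $\cX=\Spa(\cA,\cA)\setminus V(\fn)$. Consider the rational subsets on which some $T_i$ is invertible and which are defined by inequalities between monomials in $T_0,\ldots,T_h$. Their rings become perfectoid on adjoining $p^{1/p^\infty}$, and are direct summands of the resulting rings. So they are sousperfectoid, $\cX$ is an adic space, and $\cO_\cX$ is acyclic on these subsets (see~\cite[Thm.~5.2.6, Prop.~6.3.4]{SW}; the case $h=1$ is treated in \S13.1 there).

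Let $\Delta$ be the closed simplex of ratios $(s_0:\ldots:s_h)$ with $s_i\geq0$. There is a continuous map $\rad:\cX\to\Delta$ given by $s_i=-1/\log|T_i|$, computed at the rank one generisation. Each point of $\Delta$ has arbitrarily small neighbourhoods defined by monomial inequalities as above. So $R\rad_*\cO_\cX$ is a single sheaf $\cF$. Finally put
\[
\cI=H^h(\Spec\cA\setminus V(\fn),\cO)=H^{h+1}_\fn(\cA)=M^{\otimes_Wh}\otimes\Q_p/\Z_p .
\]
Concretely, $\cI=\bigoplus_\um(W[1/p]/W)T^\um$, summed over $\um\in\Z[1/p]^h$ with all $m_i<0$.

\begin{lemma}\label{lem:top}
The natural, $\Gamma$-equivariant map $\cI\to H^h(\cX,\cO_\cX)=H^h(\Delta,\cF)$ is bijective.
\end{lemma}
\bPf Use the \v Cech complex of the sets $\cX_i=\{|T_s|\leq|T_i|\text{ for all }s\}$, $0\leq i\leq h$. The functions on their intersection are the series $\sum b_\um T^\um$, over $\um\in\Z[1/p]^h$, with $b_\um\in W[1/p]$ and $v_p(b_\um)+\sum m_i\to\infty$. Those extending to $\bigcap_{s\neq i}\cX_s$ are the series supported on $m_i\geq0$ if $i\geq1$, and the series with all $b_\um\in W$ if $i=0$. The quotient by the sum of these subgroups is $\cI$.\ePf

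Fix $a_0\in\cO_F$ and consider the following elements of $\cA^\Gamma$:
\[
P_1=1+\Psi_{a_1}+\ldots+\Psi_{a_1}^{p^n-1},\qquad P_s=\Psi_{a_s}^{p^n}-1\quad(2\leq s\leq h).
\]
The fraction $\Psi_{a_0}/(P_1\cdots P_h)$ defines a local cohomology class $\eta\in H^h_{(P_1,\ldots,P_h)}(\cA^\Gamma)$.

Let $\Delta^\circ=\{s_1\cdots s_h\neq0\}$ and $\cX^\circ=\rad\inv(\Delta^\circ)$. Note that $\cX^\circ$ contains points of characteristic $p$. By Lemmas~\ref{lem:Psi} and~\ref{lem:y}, the common zeros of the $P_s$ on $\cX^\circ$ all have characteristic zero, and are the points $\ui\in\Omega^\circ$ with
\begin{equation}\label{eq:zeros}
p^ny(\ui)\in\fD_F\inv,\qquad\psi(a_1y(\ui))\neq1 .
\end{equation}
The image of $\ui$ in $\Delta^\circ$ determines, and is determined by, $\unu=(\nu(\iota_1),\ldots,\nu(\iota_h))\in\Z^h$. We call it $s_\unu$. Condition~(\ref{eq:zeros}) bounds $v(y(\ui))$, hence also $\sum\nu_i$. So only finitely many $\Gamma$-orbits of points $s_\unu$ occur. Pull $\eta$ back to $\cX$, take the part supported above $s_\unu$, and let $\eta_\unu\in\cI$ be its image in $H^h(\Delta,\cF)$.

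\begin{lemma}\label{lem:sum}
The sum of the $\eta_\unu$, over representatives of the $\Gamma$-orbits in $\Z^h$, vanishes in the module of coinvariants $\cI_\Gamma$.
\end{lemma}
\bPf The constant term of $P_1$ is $p^n$. So $P_1$ does not vanish at points where all the ratios $s_i/s_0$ with $i\geq1$ are sufficiently small. If $h=1$, the sum is therefore the image of the whole of $\eta$. This is zero because $H^1(\Spec\cA,\cO)=0$.

Let $h\geq2$. The group $\Gamma$ acts freely and properly discontinuously on $\Delta^\circ$, with quotient
\[
\Delta'\cong[0,\infty)\times(\mathbb R/\Z)^{h-1},
\]
the first coordinate being $s_0/(s_1\cdots s_h)^{1/h}$. Let $\cF'$ be the sheaf on $\Delta'$ induced by $\cF$. It is the sheaf of $\Gamma$-coinvariants of the direct image with proper supports of $\cF|_{\Delta^\circ}$. Since $\Delta'$ has dimension $h$, the functor $H^h_c(\Delta',\cdot)$ is right exact. We obtain
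\[
H^h_c(\Delta',\cF')=H^h_c(\Delta^\circ,\cF)_\Gamma\longrightarrow H^h(\Delta,\cF)_\Gamma=\cI_\Gamma .
\]
Pulling $\eta$ back along the morphism of locally ringed spaces $\cX^\circ/\Gamma\to\Spec\cA^\Gamma$ gives a class on $\Delta'$ with finite support. Its image under the above map is the sum in question.

Every point of $\Delta^\circ$ has a $\Gamma$-translate for which the ratios of $s_1,\ldots,s_h$ lie in a fixed compact set. So by the first remark, the zeros of $P_1$ alone lie above a compact subset of $\Delta'$. The image of $\eta$ in $H^h_c(\Delta',\cF')$ therefore factors through $H^h_{(P_1)}(\cA^\Gamma)$. This group is zero because $h\geq2$.\ePf

To compute $\eta_\unu$, write $\xi_i$ and $\mu_i$ for $\varphi^{\nu_i}\xi$ and $\varphi^{\nu_i}\mu$ in the $i$th variable. Put $\fJ=(\xi_1,\ldots,\xi_h)$ and $B=(\cA/\fJ)[1/p]$. The maps $\vartheta\varphi^{-\nu_i}$ identify $B$ with a completed tensor product of $h$ Frobenius twists of $E$. Its points are the $\ui\in\Omega^h$ lying over $\unu$, and $x_1\otimes\ldots\otimes x_h$ has the value $\prod\iota_i(x_i)$ at $\ui$. The $\mu_i$ form a $B$-basis of $(\fJ/\fJ^2)[1/p]$.

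Let $B^{\rm alg}\subset B$ be the tensor product of the subfields $F^{\rm ab}W$. It is dense and is a union of finite \'etale $W[1/p]$-algebras, so its elements are determined by their values. Idempotents of $B$ are also determined by their values, since a non-zero Banach algebra has a point. Hence they lie in $B^{\rm alg}$. So do the roots of unity of $B$, being linear combinations of idempotents after a finite extension of scalars.

Let $\phi_0=\mathbf 1_{a_0+a_1+p^n\cO_F}-\mathbf 1_{a_0+p^n\cO_F}$. Thus $\hat\phi_0(y)=p^{-nh}\psi(a_0y)(\psi(a_1y)-1)$ for $y\in p^{-n}\fD_F\inv$, and $\hat\phi_0$ vanishes elsewhere.

\begin{lemma}\label{lem:local}
Up to a factor in $\Z_p^\times$ independent of $\unu$, the class $\eta_\unu$ is the image under
\[
x_1\otimes\ldots\otimes x_h\longmapsto\varphi^{\nu_1}\{x_1\}\otimes\ldots\otimes\varphi^{\nu_h}\{x_h\}
\]
of an element $\rho_\unu\in B^{\rm alg}$ whose value at $\ui$ is
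\[
\frac{|y(\ui)|\,\hat\phi_0(y(\ui))}{\det(\iota_i(a_s))_{i,s}}\quad\text{if }\ui\in\Omega^\circ,\qquad0\quad\text{otherwise.}
\]
\end{lemma}
\bPf We first show that there is an idempotent $e\in B$, supported on the points~(\ref{eq:zeros}), such that the $P_s$ vanish in $eB$ and their Jacobian determinant $J$ with respect to the $\mu_i$ is a unit of $eB^{\rm alg}$. This may be checked after a finite extension of scalars. Then $B$ splits into factors according to the embeddings $\tau_i=\iota_i|_F$, and only factors with distinct $\tau_i$ matter.

On such a factor $\ell_{\tau_i}(T_i)=0$, by~(Z). So modulo $\fJ^2$ we have $\cL_{\tau_i}=\ell_i'\mu_i$ for some $\ell_i'$ in this factor, and
\begin{equation}\label{eq:dlog}
\log\Psi_a=\sum_i\tau_i(a)\ell_i'\mu_i .
\end{equation}
In particular $\log\Psi_a=0$ modulo $\fJ$. As $\Psi_a^{p^j}$ tends to $1$, it follows that $\Psi_a$ is a root of unity there. So it lies in $B^{\rm alg}$, and $e$ exists.

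The product $\prod\ell_i'$ is $N(w)$ times the tensor product of the values of $N(\ell)/\varphi^{\nu_i}\mu$ at $\vartheta\varphi^{-\nu_i}$. By~(\ref{eq:ell}) these elements of $E$ are fixed by $\sigma_x$ for all $x\in\cO_F^\times$. So they lie in $FW$ by the Ax--Sen--Tate theorem, and $\prod\ell_i'$ lies in $B^{\rm alg}$. Now $\tilde\ui(\mu_i)\equiv\kappa(\iota_i)\mu$ modulo $\xi^2$. By Lemma~\ref{lem:y}, $\ell_i'$ therefore has the value $\tau_i(y(\ui))/\kappa(\iota_i)$ at $\ui$. By~(\ref{eq:dlog}), $J$ is the element of $eB^{\rm alg}$ with values
\[
\frac{p^{nh}\det(\iota_i(a_s))}{\psi(a_1y(\ui))-1}\cdot\frac{N(y(\ui))}{\prod_i\kappa(\iota_i)}\neq0 .
\]

Thus the $P_s$ and the $\xi_i$ generate the same ideal on a Zariski neighbourhood of $\Spec eB$, which is closed in $\Spec\cA\setminus V(\fn)$. By the transformation law for generalised fractions, the part of $\eta$ supported there is the fraction $e\Psi_{a_0}J\inv/(\mu_1\cdots\mu_h)$. Its image in $\cI$ is, up to a universal sign, the image of $e\Psi_{a_0}J\inv$ under the map in the statement. The last assertion of Lemma~\ref{lem:y} completes the proof.\ePf

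\Pfof{Proposition~\ref{prop:key}} Extend the given embeddings of $L$ to a tuple $\ui^0\in\Omega^\circ$. Let $\Omega_i=\{\iota_i^0\sigma_x:x\in F^\times\}$ and put
\[
\Sigma(\phi)=\frac1{\det(\iota_i^0(a_s))}\ \sum_{\ui\in(\prod_i\Omega_i/U)/\Gamma}|y(\ui)|\,\hat\phi(y(\ui))\det(\iota_i(b_t))_{i,t}.
\]
The denominator is a unit times $\sqrt{N\fD_F}$. Write $\iota_i=\iota_i^0\sigma_{x_i}$. By Lemma~\ref{lem:y}, the map $\ui\mapsto(y(\ui),\sigma_{x_1},\ldots,\sigma_{x_h})$ identifies the index set with
\[
\{(y,g_1,\ldots,g_h)\in(F^\times/U)\times D^h:\ \sigma_yg_1\cdots g_h=\sigma_{y(\ui^0)}\}.
\]
So $\Sigma(\phi)$ is a unit times the coefficient of $\sigma_{y(\ui^0)}$ in~(\ref{eq:key}). Replacing $c_1$ by its Galois conjugates gives the other coefficients. It therefore suffices to show that $\Sigma(\phi)\in\fo$.

If we increase $n$ and keep $r$ fixed, the elements $b_t$ are compatible under traces, so $\Sigma(\phi)$ is unchanged. We may thus suppose that $\phi$ factors through $\cO_F/p^n$. Having sum zero, $\phi$ is then a $\Z$-linear combination of functions $\mathbf 1_{a_0+a_s+p^n\cO_F}-\mathbf 1_{a_0+p^n\cO_F}$. Renumbering the basis, we may assume $\phi=\phi_0$.

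The values of $\rho_\unu$ are invariant under $U^h$, so $\rho_\unu$ lies in the tensor product of the subfields $LW$. By Lemma~\ref{lem:beta}, the map
\[
\beta=\beta_1\otimes\ldots\otimes\beta_h:\cI\longrightarrow W[1/p]/W
\]
is $\Gamma$-invariant. By Lemmas~\ref{lem:beta} and~\ref{lem:local} it takes $\eta_\unu$, up to a fixed unit, to the class of $\sum_\ui\rho_\unu(\ui)\prod_i\iota_i(b_i)$, where $\ui$ runs over the elements of $(\Omega/U)^h$ lying over $\unu$. Now sum over $\unu$ modulo $\Gamma$. The function $y$ is symmetric, while $\det(\iota_i(a_s))$ is alternating. So collecting the $h!$ orderings of the embeddings of $F$ turns $\prod_i\iota_i(b_i)$ into $\det(\iota_i(b_t))$, and the total is $\Sigma(\phi_0)$. By Lemma~\ref{lem:sum} it lies in $W$. This proves the Proposition, and with it Claim~\ref{claim} and Theorem~\ref{thm:main}.\ePf

\section{Remarks and Examples}\label{sec:rem}
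\subsection{The Exponent $\delta'$}
Let $k=\Q(\sqrt5)$, $K=k(\sqrt{-1})$ and $p=5$, and let $\chi$ be the non-trivial character of $G$. The prime $(\sqrt5)$ splits in $K$, so $\delta=2$ and $\delta'=1$. We can compute $\SKk$ directly from~(\ref{eq:Phi}). Here $L(0,\chi)=L(0,\chi_{-4})L(0,\chi_{-20})=1$, and $g(\chi)$ and $N\ff(\chi)$ are $5$-adic units. The logarithm maps the units of $\Q_5(\sqrt5)$ onto its maximal ideal, so the values of $\chi$ on the regulator make up $5\sqrt5\,\Z_5$. Therefore
\[
\SKk=5(1-c)\Z_5G .
\]
Thus~(\ref{eq:old}) does not extend to primes ramified in $k$, and the exponent in Corollary~\ref{cor:IC} cannot be increased in general.

\subsection{The Prime $2$}
Let $k=\Q(\sqrt{21})$, $K=k(\sqrt{-3})$ and $p=2$. No finite prime ramifies in $K/k$, and $L(0,\chi)=L(0,\chi_{-3})L(0,\chi_{-7})=1/3$. The prime $2$ is inert in $k$ and then splits in $K$, so $\delta'=2$. In the unramified quadratic extension of $\Q_2$, the logarithms of the units have index $8$ in the ring of integers. Hence $\chi(\SKk)=8\Z_2$ and $\SKk=4(1-c)\Z_2G$. So equality can hold in part~2 of Corollary~\ref{cor:Cl}.

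\subsection{The Congruence Conjecture}
Conjecture~5.4 of~\cite{So1} and its generalisation in~\cite{So2} describe $\sKk$ modulo $p^{n+1}$ by Hilbert symbols with the Rubin--Stark element of the maximal real subfield $K^+$ of $K$. Corollary~\ref{cor:IC} supplies the integrality which these congruences presuppose. We have not proved the congruences themselves. They also presuppose Stark's conjecture for $K^+/k$, on which our method gives no information.

\begin{thebibliography}{BBDS}
\bibitem[Ab]{Ab} V.~Abrashkin, \emph{The field of norms functor and the Br\"uckner--Vostokov formula}, Math. Ann. 308 (1997).
\bibitem[At]{At} M.~Atsuta, \emph{On zeta elements and functional equations for Tate motives over totally real fields}, arXiv:2601.14668.
\bibitem[BB]{BB} W.~Bley and D.~Burns, \emph{Equivariant epsilon constants, discriminants and \'etale cohomology}, Proc. London Math. Soc. 87 (2003).
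\bibitem[BC]{BC} W.~Bley and A.~Cobbe, \emph{Equivariant epsilon constant conjectures for weakly ramified extensions}, Math. Z. 283 (2016).
\bibitem[Br]{Br} M.~Breuning, \emph{Equivariant local epsilon constants and \'etale cohomology}, J. London Math. Soc. 70 (2004).
\bibitem[BBDS]{BBDS} D.~Bullach, D.~Burns, A.~Daoud and S.~Seo, \emph{Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems}, arXiv:2111.14689.
\bibitem[BF]{BF} D.~Burns and M.~Flach, \emph{Tamagawa numbers for motives with (non-commutative) coefficients}, Doc. Math. 6 (2001).
\bibitem[BG]{BG} D.~Burns and C.~Greither, \emph{On the equivariant Tamagawa number conjecture for Tate motives}, Invent. Math. 153 (2003).
\bibitem[BS]{BS} D.~Burns and T.~Sano, \emph{On functional equations of Euler systems}, arXiv:2003.02153.
\bibitem[Co]{Co} R.~Coleman, \emph{Division values in local fields}, Invent. Math. 53 (1979).
\bibitem[DKS]{DKS} S.~Dasgupta, M.~Kakde and J.~Silliman, \emph{On the minus part of the equivariant Tamagawa number conjecture for an abelian CM extension of a totally real field}, arXiv:2312.09849.
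\bibitem[Fa]{Fa} L.~Fargues, \emph{Simple connexit\'e des fibres d'une application d'Abel--Jacobi et corps de classes local}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[Fl]{Fl} M.~Flach, \emph{On the cyclotomic main conjecture for the prime $2$}, J. reine angew. Math. 661 (2011).
\bibitem[FK]{FK} T.~Fukaya and K.~Kato, \emph{A formulation of conjectures on $p$-adic zeta functions in noncommutative Iwasawa theory}, Amer. Math. Soc. Transl. Ser.~2, 219 (2006).
\bibitem[Jo]{Jo} A.~Jones, \emph{Dirichlet $L$-functions at $s=1$}, Ph.D. thesis, King's College London, 2007.
\bibitem[Ka]{Ka} K.~Kato, \emph{Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{\rm dR}$, Part II}, preprint, 1993.
\bibitem[Mi]{Mi} J.~S.~Milne, \emph{Arithmetic Duality Theorems}, 2nd ed., 2006.
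\bibitem[SW]{SW} P.~Scholze and J.~Weinstein, \emph{Berkeley Lectures on $p$-adic Geometry}, Ann. of Math. Studies 207, 2020.
\bibitem[So1]{So1} D.~Solomon, \emph{On twisted zeta-functions at $s=0$}, arXiv preprint, April 2004.
\bibitem[So2]{So2} D.~Solomon, \emph{Abelian $L$-functions at $s=1$ and explicit reciprocity for Rubin--Stark elements}, Acta Arith. 143 (2010); arXiv:math/0702387.
\end{thebibliography}
\end{document}
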